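\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{DEF}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\bL{\mathbf L}\def\cA{\mathcal A}\def\cR{\mathcal R}\def\cL{\mathcal L}
\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cV{\mathcal V}\def\cM{\mathcal M}
\def\ep{\varepsilon}\def\om{\omega}\def\Om{\Omega}\def\sig{\sigma}
\def\del{\delta}\def\gam{\gamma}\def\lam{\lambda}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Fluctuations for Isaacs Equations]{Gaussian Fluctuations in the Stochastic Homogenization of Integro-Differential and Second Order Isaacs Equations}
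\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniformly elliptic Isaacs equations of order $\sig\in(0,2]$ which contain an i.i.d.\ forcing term of arbitrarily small amplitude. The nonlinearity need not be convex or differentiable, and the solutions need not be classical. We prove that the effective operator is always continuously differentiable. Around every $C^{\sig+\gam}$ solution of the effective equation, the fluctuations produced by the forcing obey the same optimal bounds as for a linear equation, and they satisfy a central limit theorem at the scale $\ep^{n/2}$. The proof uses no linearized equation. It rests on the fact that Jacobian determinants with respect to the noise variables are null Lagrangians.
\end{abstract}
\keywords{Homogenization, Isaacs Equations, Nonlocal Elliptic Equations, Central Limit Theorem}
\subjclass[2020]{35B27, 35J60, 47G20, 49N70, 60F05}
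\maketitle

\section{Introduction And Main Result}

\subsection{A Brief Introduction}
This paper concerns the size and the law of the random error in the homogenization of
\begin{equation}\label{eq:main}
u^\ep=F\big(p_0+\bL u^\ep,\tfrac x\ep,\om\big)+g(x)\quad\text{in }\R^n .
\end{equation}
Here $p_0$ is a constant. For $\sig<2$, $\bL u$ is a vector of integro-differential operators of order $\sig$, and for $\sig=2$ it is the Hessian $D^2u$. The environment is $\om=(\xi,\zeta)$, and
\begin{equation}\label{eq:F}
\begin{split}
F(p,x,\om)&=F_0(p,x,\zeta)+\sum_{z\in\Z^n}\xi_z\,\chi(x-z),\\
F_0(p,x,\zeta)&=\inf_\alpha\sup_\beta\big\{a^{\alpha\beta}(x,\zeta)\cdot p+f^{\alpha\beta}(x,\zeta)\big\}.
\end{split}
\end{equation}
The $\xi_z$ are independent, and $\chi$ is a bump which may be as small as we like. The operator $F_0$ may be constant, periodic or random in $x$.

Qualitative homogenization is due to Caffarelli, Souganidis and Wang \cite{CSW} for $\sig=2$, and to Schwab \cite{Schwab} for nonlocal classes which admit an Aleksandrov--Bakelman--Pucci (ABP) estimate. The limit solves
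\begin{equation}\label{eq:eff}
\bar u=\bar F(p_0+\bL\bar u)+g\quad\text{in }\R^n .
\end{equation}
For linear equations the optimal size of the error is found by differentiating the solution with respect to the environment and estimating the resulting Green function. For Isaacs equations this program stalls at the outset. The function $F$ is only Lipschitz and $\bL u^\ep$ is not known to exist, so there is no linearized equation. The ABP estimate bounds the derivative of the solution only in an $L^k$ space with $k$ close to $1$, while a variance bound needs $k=2$. We show that the forcing term overcomes both difficulties.

\subsection{Main Theorems and Propositions}
Assumptions (A1)--(A3) of Section \ref{sec:assume} are in force throughout. Put
\[
\cE(\ep)=\ep^{n/2}\ \text{ if }n<2\sig,\qquad
\ep^{\sig}|\log\ep|^{1/2}\ \text{ if }n=2\sig,\qquad
\ep^{\sig}\ \text{ if }n>2\sig .
\]
The approximate corrector $v_{R,p}$ is the bounded solution of
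\begin{equation}\label{eq:corr}
R^{-\sig}v_{R,p}=F(p+\bL v_{R,p},x,\om)\quad\text{in }\R^n .
\end{equation}
We write $e_{R,p}=R^{-\sig}v_{R,p}$. Its limit as $R\to\infty$ is $\bar F(p)$.

\begin{thm}\label{thm:A}
The effective operator $\bar F$ is continuously differentiable. If $F_0$ is nonrandom, then for every $k<\infty$ and $R\ge2$,
\begin{equation}\label{eq:rate}
\sup_x\|e_{R,p}(x)-\bar F(p)\|_{L^k(\Om)}\le C_k\,\cE(1/R),
\end{equation}
locally uniformly in $p$.
\end{thm}

Let $\E'$ denote expectation over $\xi$. It equals $\E$ when $F_0$ is nonrandom.

\begin{thm}\label{thm:B}
There is a continuous function $\cV>0$, depending only on the law of $F$, with the following property. Suppose that $g\in C^\gam(\R^n)$ and that the solution of \eqref{eq:eff} lies in $C^{\sig+\gam}(\R^n)$ for some $\gam>0$. Set $\bar p=p_0+\bL\bar u$. Then for $k<\infty$ and $\ep\le1/2$,
\begin{equation}\label{eq:ptwise}
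\sup_x\|u^\ep(x)-\E'u^\ep(x)\|_{L^k(\Om)}\le C_k\,\cE(\ep).
\end{equation}
For each $\varphi\in C_c(\R^n)$, as $\ep\to0$,
\begin{equation}\label{eq:clt}
\ep^{-n/2}\int\varphi\,(u^\ep-\E'u^\ep)\,dx\ \longrightarrow\
\mathcal N\Big(0,\int\cV(\bar p)\,\bar m^2\,dx\Big)\quad\text{in law.}
\end{equation}
Here $\bar m\in L^1\cap L^2$ is the unique solution of $\bar m-\bL\cdot(D\bar F(\bar p)\,\bar m)=\varphi$.
\end{thm}

\begin{rem}
The regularity hypothesis concerns only $\bar u$. It holds when $g$ is constant, and every smooth $\bar u$ with bounded derivatives arises from some $g$. For Lipschitz $g$ it is automatic if $\sig\le1$ \cite{CS}, or if $F_0$ is convex or concave \cite{CC,FR}.
\end{rem}

\begin{rem}
The rate $\cE$ is attained when $F_0$ is linear with constant coefficients, since $u^\ep(x)$ is then an explicit sum of independent variables. Without the forcing, $\bar F$ need not be $C^1$: take $F_0$ to be a Pucci operator.
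\end{rem}

\begin{rem}
The results have three limitations. If $F_0$ is itself random, Theorem \ref{thm:B} describes only the fluctuations due to $\xi$. We give no rate for $\E u^\ep-\bar u$ when $g$ is nonconstant. We do not treat boundary value problems.
\end{rem}

The estimate which improves on ABP is the following.

\begin{prop}[Sensitivity]\label{prop:sens}
Under the hypotheses of Theorem \ref{thm:B}, for $1\le k<\infty$,
\[
\ep^n\sum_{z\in\Z^n}\E\Big|\ep^{-n}\frac{\partial}{\partial\xi_z}\int\varphi\,u^\ep\,dx\Big|^k\le C_k .
\]
\end{prop}

\subsection{Organization of The Paper}
Section \ref{sec:back} discusses earlier work and the method. Section \ref{sec:corr} gives a crude rate for \eqref{eq:corr}. Section \ref{sec:lin} constructs the derivative of the solution map, and Section \ref{sec:null} identifies its large scale behavior. Section \ref{sec:mom} proves Proposition \ref{prop:sens}, and Section \ref{sec:proof} completes the proofs of the theorems. Facts about extremal operators are in Section \ref{sec:app}.

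\subsection{Assumptions}\label{sec:assume}
\textbf{(A1) Ellipticity.} If $\sig<2$, then $\bL=(L_1,\dots,L_N)$ with
\[
L_iu(x)=\int_{\R^n}\big(u(x+y)+u(x-y)-2u(x)\big)\frac{k_i(y/|y|)}{|y|^{n+\sig}}\,dy,
\]
where the $k_i$ are even, Lipschitz and linearly independent. The $a^{\alpha\beta}$ take values in a compact convex set $\cA\subset\R^N$, and $\sum a_ik_i>0$ for all $a\in\cA$. If $\sig=2$, then $\R^N$ is the space of symmetric matrices and $\cA$ is a compact convex set of positive definite matrices.

This includes the kernels $y^TA^{\alpha\beta}(x)y/|y|^{n+\sig+2}$ of \cite[Theorem 1.1]{Schwab} with uniformly positive $A^{\alpha\beta}$. We set $M^+(p)=\max_{a\in\cA}a\cdot p$, $M^-(p)=\min_{a\in\cA}a\cdot p$, and $M^\pm u=M^\pm(\bL u)$.

\textbf{(A2) The Environment.} The $\xi_z$ are uniform on $[0,1]$. The $\zeta_z$, $z\in\Z^n$, are identically distributed in a compact metric space. All of these variables are independent. Thus $\Om$ is a compact product space, with shifts $\tau_z$. The function $F_0$ is continuous, the $f^{\alpha\beta}$ are uniformly bounded, $F_0(p,x+z,\zeta)=F_0(p,x,\tau_z\zeta)$, and $F_0(p,x,\cdot)$ depends only on the $\zeta_z$ within a fixed distance of $x$. The function $\chi\ge0$ is Lipschitz with compact support, and $\sum_z\chi(\cdot-z)$ is a positive constant $c_\chi$.

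\textbf{(A3) Comparison.} If bounded semicontinuous functions satisfy $F_0(p+\bL u,x)\ge f_1$ and $F_0(p'+\bL v,x)\le f_2$ in an open set, with $f_1,f_2$ continuous, then $M^+(p-p'+\bL(u-v))\ge f_1-f_2$ there.

Inequalities are meant in the viscosity sense. Assumption (A3) plays the role of the uniqueness hypothesis in \cite{Schwab}. It is standard when the $a^{\alpha\beta}$ are constant and the $f^{\alpha\beta}$ are equicontinuous \cite{CC,CS}. With Perron's method it makes \eqref{eq:main} and \eqref{eq:corr} well posed.

\subsection{Notation}
\begin{enumerate}
\item $\chi_z=\chi(\cdot-z)$, and $\varrho_K$ is a standard even mollifier at scale $K$.
\item $\varpi(x)=(1+|x|^2)^{-(n+\sig)/2}$ and
$\|f\|_{r,s}=\int\varpi(y)\big(\fint_{B_r(ry)}|f|^s\big)^{1/s}dy$.
\item $\cR_r^\pm f$ is the bounded solution of $v-r^\sig M^\pm v=f$. For $A\in\cA$, $\cR^A_r=(1-r^\sig A\cdot\bL)^{-1}$.
\item $q$ is the exponent of Lemma \ref{lem:upper}, and $\kappa=n/q<\sig$. We decrease $\gam$ so that it is below the exponent of Theorem \ref{thm:harnack} and $\sig+\gam<\lfloor\sig\rfloor+1$.
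\item An \emph{observable} is a functional $\ell(w)=\int w\,a\cdot\bL\phi\,dx$ with $a\in\cA$ and $\phi\in C_c^\infty$. We write $\ell_y(w)=\ell(w(y+\cdot))$.
\item Kernels act on functions from the left and on measures from the right, and $m(f)=\int f\,dm$. The sign $\fint$ also denotes averages over finite sets.
\end{enumerate}

\section{Background and Main Ideas}\label{sec:back}

\subsection{Background}
For second order fully nonlinear equations, Caffarelli and Souganidis \cite{CSo} proved a subalgebraic rate, and Armstrong and Smart \cite{AS} an algebraic rate with a small exponent. Optimal rates in nondivergence form were found for \emph{linear} equations by Armstrong and Lin \cite{AL}, and on the lattice by Guo, Sprekeler and Tran \cite{GT,GST}. These follow the sensitivity method of Gloria and Otto \cite{GO}. In divergence form, nonlinear equations with smooth nonlinearities are treated through their linearizations by Armstrong, Ferguson and Kuusi \cite{AFK} and by Fischer and Neukamm \cite{FN}. We know of no published optimal rate or central limit theorem for uniformly elliptic Isaacs equations, local or nonlocal.

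The nonlocal theory of \cite{Schwab} rests on the ABP estimate of Guillen and Schwab \cite{GS}. Jiang and Xu \cite{JX} showed that integral ABP estimates fail for general kernels comparable to that of the fractional Laplacian. Hao and Zhang \cite{HZ} proved the corresponding Krylov estimate for homogeneous kernels. Linear nonlocal models are studied in \cite{CCKW,KKM}.

Several of our tools are borrowed. Section \ref{sec:corr} is in the spirit of \cite{CSo} and uses Evans' perturbed test functions \cite{Evans}. Section \ref{sec:mom} combines the compactness methods of Avellaneda and Lin \cite{AvL} and Savin \cite{Savin} with the covering argument of Caffarelli and Peral \cite{CP}. That disorder can remove corners of a limiting quantity is familiar from Aizenman and Wehr \cite{AW}, although their mechanism is different. The main new ingredients are Lemma \ref{lem:cycle} and Section \ref{sec:null}.

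\subsection{Main Ideas For Proposition \ref{prop:sens}}
The solution depends on $g$ in a Lipschitz way, so it has a derivative for almost every $g$. This derivative is a Markov resolvent. It has no pointwise coefficients, but it has coarse coefficients $A_r(x)$ at every scale $r$. If $A_r$ is nearly constant at all large scales, then Calder\'on--Zygmund theory gives Proposition \ref{prop:sens}. The difficulty is that derivatives of Lipschitz maps are unstable. A tiny perturbation from far away could change $A_r$ completely.

Derivatives are stable in the weak sense, however. Let $W_y$ be a local observable of the solution near the site $y$. Integration by parts in $\xi_y$ expresses the mean of $\partial W_y/\partial\xi_y$ through the solution itself, which is stable. To turn this mean into a spatial average we need decorrelation between sites, and we cannot differentiate twice. We use instead the identities
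\[
\E\det\big(\partial W_y/\partial\xi_z\big)_{y,z\in I}=0,
\]
which hold for all finite sets $I$ and need only Lipschitz regularity. The off-diagonal entries are mostly small, and their products around cycles are bounded. This gives concentration of the diagonal in every $L^k(\Om)$. The averaged response to the noise is therefore deterministic. That response is the fundamental solution of the coarse operator, so it determines $A_r$.

\section{A First Rate For The Corrector Equation}\label{sec:corr}

We keep $p$ in a large fixed ball $\mathcal P$. By (A3) and Theorem \ref{thm:harnack}, $e_R=e_{R,p}$ is bounded, continuous in $\om$, and $[e_R]_\gam\le CR^{-\gam}$. Also $e_{R,p}-e_{R,p'}\le M^+(p-p')$. A smooth barrier shows that altering $\om$ outside $B_S$ changes $e_R(0)$ by at most $C(R/S)^\sig$. For $r<R$ and $\lam=(r/R)^\sig$, (A3) applied to $v_R-v_r$ gives
\begin{equation}\label{eq:twoscale}
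\cR_R^-e_r\le\frac{e_R-\lam e_r}{1-\lam}\le\cR_R^+e_r .
\end{equation}

\begin{lem}\label{lem:crude}
There are a function $\bar F$ with $\bar F(p)-\bar F(p')\le M^+(p-p')$ and a modulus $\del(R)=Ce^{-c\sqrt{\log R}}$ such that the event
\[
\cG_R=\big\{|e_{\sqrt R,p}-\bar F(p)|\le\del(R)\text{ in }B_{R^2}\text{ for all }p\in\mathcal P\big\}
\]
has probability at least $1-C\exp(-cR^{1/4})$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
Fix $p$. Put $t_j=2^{-j}$ and $R_{j+1}=t_j^{-b}R_j$, where $b=2q+1+1/\sig+1/\gam$. Starting from a large $j$, a large $R_j$ and the whole range of $e_{R_j}$, we construct intervals $I_j$ with $\P(e_{R_j}(0)\notin I_j)\le t_j^q$.

Write $r=R_j$ and $t=t_j$. Up to an error $Ct$, the function $e_r$ is constant on unit cells and has range of dependence $Crt^{-1/\sig}$. One half of $I_j$, say the lower, contains $e_r(0)$ with probability at least $1/3$. Let $R\ge R_{j+1}$. Apply Hoeffding's inequality on sublattices. Outside an event of probability $2\exp(-cR/(tR_{j+1}))$ we get $\|\mathrm{dist}(e_r,I_j)\|_{R,q}\le Ct$, and $e_r$ is within $Ct$ of the lower half on a quarter of $B_R$.

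By \eqref{eq:twoscale} and Lemmas \ref{lem:upper} and \ref{lem:lower}, $e_R(0)$ then lies in
\[
I_{j+1}=[\min I_j-Ct,\ \max I_j-c|I_j|+Ct].
\]
This closes the induction. The intervals shrink geometrically to a point $\bar F(p)$, while $\log R_j\le Cj^2$. Given $R$, use the bound at scale $\sqrt R$ with the largest $j$ such that $R_{j+1}\le R^{1/4}$. A union bound over unit cells and over a net in $\mathcal P$ finishes the proof.
\end{proof}

From now on we work with $u(x)=\ep^{-\sig}u^\ep(\ep x)$. It solves
\[
F(p_0+\bL u,x,\om)=\Phi(x):=(u^\ep-g)(\ep x),
\]
and $[\Phi]_\gam\le C\ep^\gam$ by Theorem \ref{thm:harnack}. The case $g=0$ is \eqref{eq:corr}.

\begin{DEF}
We call $u$ \emph{$E$-flat in $B_R(y)$ with slope $p$} if $u=\psi+w$ with $\psi,w$ bounded and continuous, $\psi\in C^{\sig+\gam}_{loc}(B_R(y))$, $p_0+\bL\psi(y)=p$, and
\[
\sup_{\R^n}|w|\le ER^\sig,\qquad [\bL\psi]_{\gam,B_R(y)}\le ER^{-\gam},\qquad \sup_{B_R(y)}|\Phi-\bar F(p)|\le E .
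\]
\end{DEF}

\begin{lem}\label{lem:start}
Let $\eta>0$. If $s$ is small and then $\ep$ is small, the following holds for every $y\in\Z^n$ with $\tau_y\om\in\cG_{1/\ep}$: $u$ is $\eta$-flat in $B_{s/\ep}(y)$, with a slope within $\eta$ of $\bar p(\ep y)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:start}]
Translate $y$ to $0$. The translates of $g$, $\bar u$ and $\bar p$ form precompact families. We claim that $u^\ep-\bar u\to0$ locally uniformly.

Suppose a subsequential limit $w$ is positive somewhere. There is a smooth bounded $\phi\ge0$, large at infinity and with $\|\bL\phi\|_\infty$ as small as we like, such that $w-\phi$ has a strict global maximum at some $x_0$, with value at least a fixed $c>0$. Let $p=\bar p(x_0)+\bL\phi(x_0)$. Then
\[
u-\ep^{-\sig}(\bar u+\phi)(\ep\,\cdot)-v_{\ep^{-1/2},p}
\]
has a global maximum within $o(1/\ep)$ of $x_0/\ep$. By (A3), $\Phi\le\bar F(p)+o(1)$ there. Hence $c\le w(x_0)\le C|\bL\phi(x_0)|$, a contradiction. The lower bound is symmetric.

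Now take $w=\ep^{-\sig}(\vartheta(u^\ep-\bar u))(\ep\,\cdot)$, where $\vartheta$ is a cutoff equal to $1$ on $B_S$. This gives flatness with $E=C(s^\gam+S^{-\sig})+o(1)$ and slope $\bar p(0)+O(S^{-\sig})$.
\end{proof}

\section{The Derivative Of The Solution Map}\label{sec:lin}

\subsection{Resolvents and Coarse Coefficients}
For fixed $\ep$, $x$ and $\om$, the number $u^\ep(x)$ is a Lipschitz function of $(p_0,g)$ for the supremum norm. A real Lipschitz function on a separable Banach space is G\^ateaux differentiable almost everywhere for any nondegenerate Gaussian measure \cite[Chapter 6]{BL}. Apply this to perturbations in $\R^N\times C^1_0$, at all rational $x$, and use Fubini's theorem. After changing $(p_0,g)$ by at most $\ep^{n+2}$ in that norm, the solution is almost surely differentiable in all directions of $\R^N\times C_0$. This change affects neither the theorems nor Lemma \ref{lem:start}. We make it tacitly and discard the null set.

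Let $R=1/\ep$. Denote by $A_R\cdot\mathbf e+\cR_Rf$ the derivative of $u^\ep(\ep\,\cdot)$ in the direction $(\mathbf e,f(\cdot/\ep))$. In particular
\[
\partial u/\partial\xi_z=G\chi_z,\qquad G:=\ep^{-\sig}\cR_{1/\ep}.
\]

\begin{lem}\label{lem:res}
There are commuting Markov kernels $\cR_r$ and continuous maps $A_r:\R^n\to\cA$, for $0<r\le1/\ep$, which agree with the above at $r=1/\ep$ and have the following properties. For $f\in C_b$, the function $v=A_r\cdot\mathbf e+\cR_rf$ satisfies
\begin{equation}\label{eq:pucci}
M^-(\mathbf e+r^\sig\bL v)\le v-f\le M^+(\mathbf e+r^\sig\bL v).
\end{equation}
For $r\le s$ and $\lam=(r/s)^\sig$,
\begin{equation}\label{eq:res}
\cR_s=\lam\cR_r+(1-\lam)\cR_s\cR_r,\qquad A_s=\lam A_r+(1-\lam)\cR_sA_r .
\end{equation}
With $\cL_r=r^{-\sig}(\cR_r-1)$, every smooth $\phi$ with bounded derivatives satisfies
\begin{equation}\label{eq:gen}
|\cL_r\phi-A_r\cdot\bL\phi|(x)\le C\,\cR_r\big[|\bL\phi-\bL\phi(x)|\big](x).
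\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:res}]
By (A3) the difference quotients satisfy \eqref{eq:pucci} with $r=R$. They are equicontinuous, so the derivative satisfies it too. Hence $\cR_R^-\le\cR_R\le\cR_R^+$. Thus $\cR_R$ is a kernel, \eqref{eq:pucci} extends to $C_b$ by stability, and $\cR_R1=1$.

For $\lam=(r/R)^\sig$ consider, in $C_b$, the equation
\[
\lam v+(1-\lam)\cR_Rv=A_R\cdot\mathbf e+\cR_Rf .
\]
Any solution satisfies \eqref{eq:pucci}, so $\|v\|_\infty\le C|\mathbf e|+\|f\|_\infty$. The method of continuity in $\lam$ gives a unique solution, which defines $A_r$ and $\cR_r$. Commutativity and \eqref{eq:res} follow algebraically. The maximum principle gives $A_r\cdot\mathbf e\le M^+(\mathbf e)$, so $A_r\in\cA$.

For \eqref{eq:gen}, take $\mathbf e=-\bL\phi(x)$ and $f=r^{-\sig}\phi\pm C|\bL\phi+\mathbf e|$, and compare $v$ with $r^{-\sig}\phi$.
\end{proof}

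Lemmas \ref{lem:upper} and \ref{lem:lower} apply to $\cR_r$, and $[\cR_rf]_\gam\le Cr^{-\gam}\|f\|_\infty$. The next lemma says that coarse coefficients at one scale control the resolvents at all larger scales.

\begin{lem}\label{lem:linhom}
Let $r\le K\le R\le1/\ep$, let $A:\R^n\to\cA$ be continuous, and let $\phi=\varrho_K*\phi_0$ with $\phi_0\in H^{\sig,2q}(\R^n)$. Then
\begin{multline*}
\big|\phi-\cR_R(\phi-R^\sig A\cdot\bL\phi)\big|(0)\\
\le C\Big(\|A_r-A\|_{R,2q}+(r/K)^{\sig/2}\Big)R^{\sig-n/2q}\|\bL\phi_0\|_{L^{2q}} .
\end{multline*}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:linhom}]
By \eqref{eq:res}, $\cR_r\phi=\cR_R(\cR_r\phi-R^\sig\cL_r\phi)$. We may replace $\cR_r\phi$ by $\phi$ on both sides, because $|\cR_r\phi-\phi|\le Cr^\sig K^{-n/2q}\|\bL\phi_0\|_{L^{2q}}$.

Comparison and the Cauchy--Schwarz inequality give
\[
\cR_r[1\wedge(|\cdot-x|/K)](x)\le C(r/K)^{\sig/2}.
\]
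Lemma \ref{lem:upper} gives $\cR_r(x,B_K(x+Ky))\le C(r/K)^\sig\varpi(y)$ for $|y|\ge3$. Hence the right side of \eqref{eq:gen} is at most
\begin{equation}\label{eq:generr}
C(r/K)^{\sig/2}\int\varpi(y)\,|\bL\phi_0|(x+Ky)\,dy .
\end{equation}
Now estimate $R^\sig\cR_R|\cL_r\phi-A\cdot\bL\phi|$ by Lemma \ref{lem:upper} and H\"older's inequality.
\end{proof}

\subsection{The Response To One Site}
If $w=Gh$, then \eqref{eq:pucci} and \eqref{eq:res} give
\begin{equation}\label{eq:green}
M^-w\le\ep^\sig w-h\le M^+w,\qquad w-\cR_sw=s^\sig\cR_s(h-\ep^\sig w).
\end{equation}

\begin{lem}\label{lem:growth}
If $|h|\le1$ is supported in $B_K$, where $K\le C/\ep$, then $\osc_{B_s}Gh\le Cs^\sig(K/s)^\kappa$ for $s\ge K$. There is $c>0$ such that for every observable $\ell$ and $1\le s\le1/\ep$,
\begin{equation}\label{eq:decay}
\#\{y\in\Z^n\cap B_s(z):|\ell_y(G\chi_z)|>s^{-c}\}\le C_\ell\,s^{n-c}.
\end{equation}
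\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
We may take $h\ge0$. Let $w=Gh$ and $T=s^\sig(K/s)^\kappa$. Lemma \ref{lem:upper} gives $0\le w\le C\ep^{-\sig}(\ep K)^\kappa$, which settles the case $s\ge1/\ep$.

For smaller $s$, \eqref{eq:green} gives $|w-\cR_sw|\le CT$. The maximum of $w$ is attained at some $x_0\in\overline{B_K}$. The function $v=\cR_s(w(x_0)-w)\ge0$ satisfies $v(x_0)\le CT$, $s^\sig M^-v\le CT$ and $s^\sig M^+v\ge-CT$. By Harnack's inequality $v\le CT$ in $B_s$, which proves the first claim.

For the second, cut off $G\chi_z-G\chi_z(z)$ outside $B_{4s}(z)$. The tails contribute $O(s^{-\kappa})$ to the equation and to the observables. Apply Lemma \ref{lem:hess} in $B_{2s}(z)$ with $\eta=Cs^{-\kappa}$ and $t=s^{-\kappa/2}$.
\end{proof}

A single entry $\ell_y(G\chi_z)$ may be large. The next lemma shows that products around cycles are not.

\begin{lem}\label{lem:cycle}
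Suppose $\ep^\sig\le1/2$. There are numbers $\pi_z>0$ such that $|\ell_y(G\chi_z)|\le C_\ell\,\pi_z/\pi_y$ for all $y,z\in\Z^n$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:cycle}]
Let $m=\sum_{j\ge1}2^{-j}\del_0\cR_{1/\ep}^j$ and $\pi_z=m(\chi_z)$. Then $m\cR_{1/\ep}\le2m$, and $(1-\ep^\sig)m\cR_1\le m$ by \eqref{eq:res}. Put $w=G\chi_z$ and $b=\chi_z+\ep^\sig w$. From \eqref{eq:green} and $\chi_z\le C\cR_1\chi_z$ we get
\[
|w-\cR_1w|\le\cR_1b,\qquad b\le C\cR_1b,\qquad m(b)\le3\pi_z .
\]
Let $t=\cR_1w(y)\ge0$ and $v_\pm=\cR_1((w-t)_\pm+b)$. Then $v_\pm\ge(w-t)_\pm$. So \eqref{eq:pucci} gives $M^-v_\pm\le v_\pm$ and $M^+v_\pm\ge-Cv_\pm$. By Theorem \ref{thm:harnack}, near $y$ both functions are comparable to their common value $v_+(y)=v_-(y)$, and
\[
|\ell_y(w)|=|\ell_y(w-t)|\le C_\ell\,v_+(y).
\]
Since $v_+-v_-=\cR_1w-t$,
\[
\min(v_+,v_-)=v_+-(\cR_1w-t)_+\le\cR_1(w-t)_+-(w-t)_++2\cR_1b .
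\]
Integrating against $m$ gives $c\,\pi_yv_+(y)\le2\ep^\sig m(w)+4m(b)\le C\pi_z$.
\end{proof}

\begin{lem}\label{lem:blow}
Consider a sequence along which $r/K\to0$, $\ep K\to0$ and $\|A_r-A\|_{K,1}\to0$, with $A$ constant. Let $|h|\le C$ be supported in $B_{CK}$. Along a subsequence, $K^{-\sig}(Gh(K\cdot)-Gh(0))$ converges locally uniformly to some $w$ with $|w|\le C(1+|x|)^{\sig-\kappa}$, and for every $\theta>0$,
\begin{equation}\label{eq:blow}
(\cR_{\theta K}h)(K\cdot)\to\theta^{-\sig}(w-\cR^A_\theta w)\quad\text{locally uniformly.}
\end{equation}
As $\theta\to0$ the right side tends to $-A\cdot\bL w$ in distributions, uniformly over all such $w$. In particular, if $h(K\cdot)\to h_0$ uniformly, then $-A\cdot\bL w=h_0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:blow}]
Compactness follows from Lemma \ref{lem:growth} and the H\"older estimate. By Lemma \ref{lem:linhom}, with mollification at scale $\sqrt{rK}$, the rescaled kernels $\cR_{\theta K}$ converge to $\cR^A_\theta$ on $C_c^\infty$. The growth bound is integrable against $\varpi$, so Lemma \ref{lem:upper} lets us pass to the limit in \eqref{eq:green}. Finally, for a test function $\phi$ we have $\theta^{-\sig}(\cR^A_\theta\phi-\phi)=A\cdot\bL\phi+o(1)\varpi$.
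\end{proof}

\section{Identifying The Coarse Coefficients}\label{sec:null}

\subsection{The Null Lagrangian}
Fix an observable $\ell$, given by $a$ and $\phi$. Fix also $\Xi\in C_c^\infty(0,1)$, a smooth function $\Theta$ with $\Theta$ and $\Theta'$ bounded, and an integer $s$. Set
\[
\hat\ell_y=\ell_y(u)+a\cdot p_0\textstyle\int\phi,\qquad
W_y=\Xi(\xi_y)\Theta(\hat\ell_y),\qquad D_{yz}=\partial W_y/\partial\xi_z .
\]
A \emph{block} is a cube of the grid $s\Z^n$ contained in $B_{R/2}$. Averaging over blocks $B$ and over their lattice points, define
\[
T=\fint_{\text{blocks}}\ \fint_{y,z\in B}\big(D_{yy}D_{zz}-D_{yz}D_{zy}\big).
\]

\begin{lem}\label{lem:null}
There is $c>0$ such that $\|T\|_{L^k(\Om)}\le CR^{-c}$ for all $k$ and all $R\le1/\ep$. Here $C$ depends on $k,\ell,\Xi,\Theta$ and $s$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:null}]
For any finite list of sites $y_i$,
\begin{equation}\label{eq:det}
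\E\det(D_{y_iy_j})_{i,j}=0 .
\end{equation}
This is trivial if a site is repeated. Otherwise $(W_{y_i})_i$ is a Lipschitz map on the cube of the variables $\xi_{y_i}$, and on each face one of its components vanishes identically. So \eqref{eq:det} is Stokes' theorem.

Let $k$ be even. Choose $k$ pairs of sites independently, each distributed as in the definition of $T$, and average \eqref{eq:det} over this choice. A permutation of the $2k$ indices links the pairs into connected groups, and the average factors over the groups. A group consisting of one pair contributes $T$. Let $T_b$ be the contribution of a group of $b\ge2$ pairs. We claim that
\begin{equation}\label{eq:Tb}
|T_b|\le C_bR^{-c'b}.
\end{equation}

Fix a permutation which connects $b$ pairs. Its product of entries is at most $C^b$ by Lemma \ref{lem:cycle}. Entries within a pair are bounded, and all entries are at most $CR^\sig$, by Lemma \ref{lem:growth}. At least $b$ entries join different pairs. Call such an entry exceptional if its modulus exceeds $R^{-c}$. By \eqref{eq:decay}, this has probability at most $CR^{-c}$ under the choice of sites.

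Let $\eta=\min(1,c/\sig)/4$. If at most $\eta b$ entries are exceptional, the product is at most $C_bR^{-cb/2}$. Otherwise, since each entry shares a pair with at most six others, at least $\eta b/7$ exceptional entries involve disjoint pairs. By independence this has probability at most $C_bR^{-c\eta b/7}$. This proves \eqref{eq:Tb}.

Now \eqref{eq:det} gives $\E T^k\le C\sum_{j<k}R^{-c'(k-j)}\E|T|^j$, and Young's inequality finishes the proof.
\end{proof}

\subsection{Good Balls}
Fix a countable dense family of observables, and sequences $\Xi\uparrow1$ and $\Theta'\uparrow1$. Enumerate the corresponding variables $T$, for all $s$, together with the variables
\[
\fint_{y\in\Z^n\cap B_{\rho R}}H(\tau_y\om)-\E H,\qquad\rho\in\{\tfrac12,1\},
\]
for $H$ in a countable dense set of local functions in $C(\Om)$.

\begin{DEF}
Let $1/\eta\le R\le1/\ep$. The ball $B_R$ is \emph{$\eta$-good with slope $p$} if $u$ is $\eta$-flat in it with slope $p\in\mathcal P$, and the first $\lfloor1/\eta\rfloor$ of these variables are at most $\eta$ in modulus. Balls centered at other lattice points are treated by translation. A \emph{good sequence with slope $p$} is a sequence of $\eta$-good balls with $\eta\to0$ and slopes tending to $p$. The data $\ep,\om,p_0,g$ may vary along it.
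\end{DEF}

By Lemma \ref{lem:null} and Hoeffding's inequality, the conditions on the enumerated variables fail with probability $O(R^{-k})$ for every $k$. So Lemma \ref{lem:start} provides good sequences with every slope.

\begin{lem}\label{lem:local}
For each observable $\ell$ and each $p$ there is a random variable $H_{\ell,p}$ such that, along every good sequence with slope $p$ and for every $H\in C(\Om)$,
\[
\limsup\fint_{y\in\Z^n\cap B_{R/2}}1\wedge|\hat\ell_y-H(\tau_y\om)|\le\E\big[1\wedge|H_{\ell,p}-H|\big].
\]
The map $p\mapsto H_{\ell,p}$ is continuous in probability.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $H^K=\ell(v_{K,p})+a\cdot p\int\phi$, which lies in $C(\Om)$. Write $u=\psi+w$. By (A3), $w-v_{K,p}$ satisfies the extremal inequalities in $B_R$ with right side $|e_{K,p}-\bar F(p)|+o(1)$. Its size is $o(R^\sig)$. By Lemmas \ref{lem:crude} and \ref{lem:hess}, the left side above with $H=H^K$ is at most some $\eta_K$, and $\eta_K\to0$. It follows that $\E[1\wedge|H^K-H^{K'}|]\le\eta_K+\eta_{K'}$. Let $H_{\ell,p}$ be the limit of $H^K$. The convergence is locally uniform in $p$, which gives continuity.
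\end{proof}

\begin{prop}\label{prop:key}
There is a map $\bar A:\R^N\to\cA$ such that, along every good sequence with slope $p$, and for any $r\to\infty$ with $r/R\to0$,
\[
\fint_{B_{R/4}}|A_r-\bar A(p)|\,dx\to0 .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We write $\limsup_R$ for limits along the good sequence.

\emph{Step 1: the averaged response is deterministic.} We claim that there are numbers $c_p(\ell)$, independent of the sequence, such that
\begin{equation}\label{eq:ward}
\lim_{s\to\infty}\limsup_R\fint_{\text{blocks}}\Big|\fint_{y\in B}\ell_y(G\chi_y)-c_p(\ell)\Big|=0 .
\end{equation}
By Lemma \ref{lem:growth}, $\ell_y(G\chi_y)$ is bounded and equicontinuous in $\ell$. So it suffices to treat the countable family. Lemma \ref{lem:cycle} and \eqref{eq:decay} give $\fint_{y,z\in B}|D_{yz}D_{zy}|\le Cs^{-c}$. Therefore
\[
\fint_{\text{blocks}}\Big(\fint_{y\in B}D_{yy}\Big)^2\le T+Cs^{-c},
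\]
and $T\to0$ along the sequence. Now
\[
D_{yy}=\Xi'(\xi_y)\Theta(\hat\ell_y)+\Xi(\xi_y)\Theta'(\hat\ell_y)\,\ell_y(G\chi_y).
\]
For $H\in C(\Om)$, the block averages of $H(\tau_y\om)$ tend to $\E H$ in the sense of \eqref{eq:ward}. To see this, replace $H$ by its average $H'$ over a large fixed cube, and use that $|H'-\E H|\in C(\Om)$ has small mean.

By Lemma \ref{lem:local}, the left side of \eqref{eq:ward}, with $-\E[\Xi'(\xi_0)\Theta(H_{\ell,p})]$ in place of $c_p(\ell)$ and with $\limsup$ in $s$, is therefore at most
\[
C_\ell\,\E|1-\Xi(\xi_0)\Theta'(H_{\ell,p})| .
\]
This tends to $0$ as $\Xi,\Theta'\uparrow1$. So these constants converge, and \eqref{eq:ward} follows.

\emph{Step 2: $A_r$ is locally almost constant.} Let $\Gamma=\cR_R(0,\cdot)$. Along a subsequence, $I(r)=\lim_R\Gamma(|A_r|^2)$ exists for all integers $r$. For fixed $s>r$, \eqref{eq:res} gives $\|\Gamma\cR_s-\Gamma\|\to0$, and hence
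\[
0\le\limsup_R\Gamma\big(\cR_s|A_r|^2-|\cR_sA_r|^2\big)\le I(r)-I(s)+C(r/s)^\sig .
\]
Thus $\limsup_sI(s)\le I(r)$ for every $r$, and $I$ has a limit at infinity. The integrand is the variance of $A_r$ under $\cR_s(x,\cdot)$. Apply Lemma \ref{lem:lower}, first to $\Gamma$ and then to $\cR_s$. With $A_B=\fint_BA_r$ we obtain
\begin{equation}\label{eq:locconst}
\lim_{r\to\infty}\limsup_{s\to\infty}\limsup_R\fint_{\text{blocks}}\fint_B|A_r-A_B|\,dx=0 .
\end{equation}

\emph{Step 3: the response determines the constant.} Fix $0\ne h\in C_c^\infty(B_1)$ and put $h_y^K=c_\chi^{-1}\sum_zh((z-y)/K)\chi_z$. For each block let
\[
w_B(x)=K^{-\sig}\fint_{y\in B}\big(Gh^K_y(y+Kx)-Gh_y^K(y)\big).
\]
For fixed $K$, $\ell(w_B)$ is a finite combination of the averages in \eqref{eq:ward}, up to $O(1/s)$. So it converges, in the same sense, to a number $c_p^K(\ell)$.

Take $r=j$ and $K=j^2$. Take $s=s_j$ large, and let $j\to\infty$ slowly along the sequence. Then all but a vanishing fraction of the blocks have two properties: $\fint_B|A_r-A_B|\to0$, and $\ell(w_B)-c_p^K(\ell)\to0$ for every $\ell$ in the countable family. We can use the same scales for two given good sequences with slope $p$.

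Choose two sequences of such blocks, from the same good sequence or from different ones. Along a subsequence, $(A_B,w_B)$ has limits $(A,w)$ and $(A',w')$. Lemma \ref{lem:blow} applies around most $y\in B$, and Lemma \ref{lem:growth} controls the other $y$. So $-A\cdot\bL w=h=-A'\cdot\bL w'$. Since $\ell(w)=\ell(w')$ for all observables, we also have $-A'\cdot\bL w=h$.

Let $\phi\in C_c^\infty$. Test the two equations for $w$ with $A'\cdot\bL\phi$ and $A\cdot\bL\phi$ respectively. This is allowed because these functions and their derivatives are $O(\varpi)$. Subtracting gives $(A-A')\cdot\bL h=0$. The Fourier transform and the linear independence in (A1) give $A=A'$.

Call the common value $\bar A(p)$. Every good sequence with slope $p$ thus has a subsequence along which $\fint_{B_{R/2}}|A_{r'}-\bar A(p)|\to0$, where $r'\to\infty$ is as slow as we like. Choose $r'=o(r)$. Then $A_r=\cR_rA_{r'}+o(1)$, and Lemma \ref{lem:upper} completes the proof.
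\end{proof}

\begin{cor}\label{cor:C1}
We have $\bar F\in C^1$ and $D\bar F=\bar A$. Under the hypotheses of Theorem \ref{thm:B}, if $\ep\to0$, $r\to\infty$ and $\ep r\to0$, then $A_r(\cdot/\ep)\to\bar A(\bar p)$ in $L^1_{loc}$, in probability.
\end{cor}

\begin{proof}[Proof of Corollary \ref{cor:C1}]
Good sequences exist for every slope, so a diagonal argument shows that $\bar A$ is continuous. By Lemma \ref{lem:start}, for small $s$ the ball $B_{s/\ep}(y)$ is good, with slope near $\bar p(\ep y)$, with probability tending to one. Proposition \ref{prop:key} gives the second statement.

Now let $g=0$ and $p_0\to p$. By \eqref{eq:res} and Lemma \ref{lem:upper}, $\E A_{1/\ep}(0)\to\bar A(p)$. For each $\ep$ we may fix the perturbation of $g$ so that $\E A_{1/\ep}(0)=D_{p_0}\E u^\ep(0)$ for almost every $p_0$. So the Lipschitz functions $p_0\mapsto\E u^\ep(0)$ converge to $\bar F$, and their gradients converge to $\bar A$ in $L^\infty_{loc}$.
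\end{proof}

\section{Moment Bounds For The Derivative}\label{sec:mom}

\subsection{Flatness At All Scales}
\begin{lem}\label{lem:improve}
There are $\theta,\eta_1\in(0,1)$ with the following property. Suppose $u$ is $E$-flat in $B_R$ with slope $p$ and $B_1(p)\subset\mathcal P$. Suppose also that $\cG_R$ holds, $E\le\eta_1$, and $\del(R)+\osc_{B_R}\Phi\le\eta_1E$. Then $u$ is $E/2$-flat in $B_{\theta R}$, with a slope within $CE$ of $p$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:improve}]
Take a sequence with $\eta_1\to0$ and $p\to p_*$. Cut off $w$ between $B_{3R/4}$ and $B_{7R/8}$, and add the remainder to $\psi$. The kernels are Lipschitz, so the functions $E^{-1}(p_0+\bL\psi-p)(R\,\cdot)$ stay bounded in $C^\gam(B_{1/2})$. Along a subsequence they converge to some $P$, and $E^{-1}(\Phi-\bar F(p))$ converges to a constant $c$.

By (A3), $w-v_{\sqrt R,p}$ satisfies the extremal inequalities with right side $CE$. Also $v_{\sqrt R,p}=o(ER^\sig)$. The H\"older estimate, applied before cutting off, lets us assume that $w(R\,\cdot)/(ER^\sig)\to W$ uniformly.

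Let $W-\phi$ have a strict global maximum at $x_0\in B_{1/2}$, and put $p'=p+E(P+\bL\phi)(x_0)$. Then $w-ER^\sig\phi(\cdot/R)-v_{\sqrt R,p'}$ has a global maximum within $o(R)$ of $Rx_0$. By (A3), $\Phi\le\bar F(p')+o(E)$ there. Minima are treated in the same way. Since $\bar F\in C^1$,
\[
D\bar F(p_*)\cdot(P+\bL W)=c\quad\text{in }B_{1/2}.
\]
Thus $\|W\|_{C^{\sig+\gam}(B_{1/4})}\le C$. Move $ER^\sig W(\cdot/R)$ from $w$ to $\psi$. The new decomposition is $(C\theta^\gam+o(1))E$-flat in $B_{\theta R}$. Here the condition on $\Phi$ follows from the last display at $x=0$. Choose $\theta<1/8$ with $C\theta^\gam<1/2$.
\end{proof}

\begin{lem}\label{lem:goodprob}
For each $\eta>0$ there is $\eta_0>0$ such that, for all $k$, all $y\in\Z^n$ and all $R\le\eta_0/\ep$, the ball $B_R(y)$ is $\eta$-good with probability at least $1-C_kR^{-k}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:goodprob}]
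Only flatness remains to be checked, and we may assume that $R$ is large. Start from Lemma \ref{lem:start}. Iterate Lemma \ref{lem:improve} along $R_j=\theta^j\eta_0/\ep\ge R$ with
\[
E_j=\max\big\{E_{j-1}/2,\ \eta_1^{-1}(\del(R_j)+C(\ep R_j)^\gam)\big\}.
\]
The modulus $\del$ is summable along geometric sequences. So $\sum E_j$ is as small as we like, and the slopes stay near $\bar p(\ep y)$. All the events $\cG_{R_j}$ hold, except with probability $C\exp(-cR^{1/4})$.
\end{proof}

\subsection{The Covering Argument}
Let $\nu\ge0$ be a finite measure and $m=\nu\cR_{1/\ep}$. By \eqref{eq:res},
\begin{equation}\label{eq:adj}
m-m\cR_r=(\ep r)^\sig(\nu-m)\cR_r .
\end{equation}
For a dyadic cube $Q$ with side $r\ge1$ and corner $x_Q$, set
\[
\av m_Q=r^{-n}\int\varpi\big(\tfrac{x-x_Q}r\big)\,dm,\qquad S_Q=(\ep r)^\sig\av\nu_Q .
\]
Call $Q$ $\eta$-good if $1/\eta\le r\le\eta/\ep$ and $B_{100nr}(x_Q)$ is $\eta$-good.

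\begin{lem}\label{lem:goodlambda}
There is $C_0$ such that for every $\del_0>0$ there is $\eta>0$ with the following property. If $Q$ is $\eta$-good, $\av m_Q\le t$ and $S_Q\le\eta t$, then the dyadic cubes $Q'\subset Q$ with side at least $1/\eta$ and $\av m_{Q'}>C_0t$ cover at most $\del_0|Q|$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:goodlambda}]
Take a sequence with $\eta\to0$, $t=1$, and convergent slopes. Rescale so that $B_{25nr}(x_Q)$ becomes $B_1$. Let $K$ and $\rho$ be the rescaled lengths $\eta^{-1}$ and $\eta^{-1/2}$. By Proposition \ref{prop:key}, $A_\rho$ tends to a constant $A$ in $L^1(B_1)$. By \eqref{eq:adj} and Lemma \ref{lem:upper}, $m$ is bounded in $L^{q/(q-1)}(B_1)$. Let $m_*$ be a weak limit.

Let $\phi\in C_c^\infty(B_{1/2})$. Then \eqref{eq:adj} gives $m(\cL_\rho\phi)\to0$. The argument for \eqref{eq:generr} gives $\cL_\rho\phi=A_\rho\cdot\bL\phi+o(1)\varpi$. Outside $B_{3/4}$ we have $|\bL\phi|\le C\|\phi\|_{L^1}\varpi$. Hence $|A\cdot\bL(m_*\mathbf 1_{B_{3/4}})|\le C$ in $B_{1/2}$, and Theorem \ref{thm:linear} gives $m_*\le C_1$ in $B_{1/3}$.

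Let $0\le f_0\le\mathbf 1_{B_{1/4}}$ and $f=\varrho_K*f_0$. For fixed $\theta$, \eqref{eq:adj} and Lemmas \ref{lem:upper} and \ref{lem:linhom} give, uniformly in $f_0$,
\begin{align*}
m(f)=m(\cR_\theta f)+o(1)&\le\int_{B_{1/3}}\cR^A_\theta f\,dm+C\theta^{\sig-n/2q}+o(1)\\
&\le C_1\int f_0+C\theta^{\sig-n/2q}+o(1).
\end{align*}
The last step uses the equicontinuity of $\cR_\theta^Af$. Therefore $(\varrho_K*m-C_1)_+\to0$ in $L^1(B_{1/4})$.

On each cube $Q'$ in the statement, $\av m_{Q'}$ is at most $C$ plus $C$ times the Hardy--Littlewood maximal function of $(\varrho_K*m-C_1)_+\mathbf 1_{B_{1/4}}$. The weak $(1,1)$ inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:moments}
Let $k\ge1$. If $Q$ is a dyadic cube with side at most $c_k/\ep$, then
\[
\E\fint_{z\in Q}m(\chi_z)^k\le C_k(\E N_Q^{2k})^{1/2},\qquad N_Q:=\av m_Q+\sup_{Q'\subset Q}S_{Q'} .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:moments}]
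Passing from a cube to a child multiplies $\av m$ by at most some $C_2$. Take $\del_0=(C_0C_2)^{-2k}/2$ and the corresponding $\eta$. Let $r(z)\ge1$ be the side of the largest dyadic cube in $Q$ which contains $z$ and is not $\eta$-good. By Lemma \ref{lem:goodprob}, all moments of $r(z)$ are bounded.

Let $\cM(z)$ be the maximum of $\av m_{Q'}$ over $Q'=Q$ and over the dyadic cubes $z\in Q'\subset Q$ with side greater than $r(z)$. For $t\ge N_Q/\eta$, the maximal cubes forming $\{\cM>t\}$ are good and have $\av m\le C_2t$. Lemma \ref{lem:goodlambda} gives
\[
|\{\cM>C_0C_2t\}|\le\del_0|\{\cM>t\}| .
\]
Hence $\fint_Q\cM^{2k}\le CN_Q^{2k}$. Since $m(\chi_z)\le Cr(z)^n\cM(z)$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sens}]
We may take $\varphi\ge0$. With $\nu=\varphi(\ep x)dx$, the quantity to be estimated is $m(\chi_z)$. On cubes with side comparable to $1/\ep$, Lemma \ref{lem:upper} gives $N_Q\le C\varpi(\ep x_Q)$. Lemma \ref{lem:moments} yields
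\begin{equation}\label{eq:sens}
\E\fint_{z\in Q}m(\chi_z)^k\le C_k\varpi(\ep x_Q)^k .
\end{equation}
Now sum over $Q$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

Order $\Z^n$ lexicographically. Let $\mathcal F_z$ be generated by $\zeta$ and by the $\xi_y$ with $y\le z$. Put $\Delta_zX=X-\int X\,d\xi_z$. Then
\begin{equation}\label{eq:mart}
X-\E'X=\sum_z\E[\Delta_zX\,|\,\mathcal F_z]
\end{equation}
is a sum of martingale differences. For $k\ge2$, Burkholder's inequality gives
\begin{equation}\label{eq:burk}
\|X-\E'X\|_{L^k}^2\le C_k\sum_z\|\partial X/\partial\xi_z\|_{L^k}^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}-- The Pointwise Bound]
Take $\nu=\del_{x_0}$, so that $\partial u^\ep(\ep x_0)/\partial\xi_z=m(\chi_z)$. Let $\mu(r)=\av m_Q$, where $Q$ is the dyadic cube of side $r$ containing $x_0$. Put $b=n-\sig$ if $n>\sig$, and $b=n/4$ otherwise. Fix a dyadic $\theta$ with $C_0\theta^b\le1/2$, and use Lemma \ref{lem:goodlambda} with $\del_0<\theta^n$. If $Q$ is good and $\theta r\ge1/\eta$, then
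\[
\mu(\theta r)\le C_0\mu(r)+C\ep^n(\ep r)^{-b}.
\]
For $r$ comparable to $1/\ep$ we have $\mu(r)\le C\ep^n$. Iterate down to the first cube which is not good. Its side has bounded moments, and below it we lose at most the $n$th power of that side. Hence $\|\mu(r)\|_{L^{2k}}\le C\ep^n(\ep r)^{-b}$.

Cover $\R^n$ by dyadic Whitney cubes around $x_0$, with sides between $1$ and $c/\ep$. There are boundedly many cubes of each non-maximal side $r$, and they have $\|N_Q\|_{L^{2k}}\le C\ep^n(\ep r)^{-b}$. The cubes of maximal side have $N_Q\le C\ep^n\varpi(\ep(x_Q-x_0))$. By Lemma \ref{lem:moments},
\[
\sum_z\|m(\chi_z)\|_{L^k}^2\le C\ep^n\sum_{r\le1/\ep\text{ dyadic}}(\ep r)^{n-2b}\le C\cE(\ep)^2 .
\]
Now \eqref{eq:burk} gives \eqref{eq:ptwise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Differentiability is Corollary \ref{cor:C1}. Let $F_0$ be nonrandom. Write $\cE=\cE(1/R)$ and $\bar e=\E e_R$, a periodic function. By \eqref{eq:ptwise} with $g=0$, $\|e_R(x)-\bar e(x)\|_{L^k}\le C\cE$.

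The equation gives $e_R\le\cR_1^+e_R+CR^{-\sig}$. So Lemma \ref{lem:upper} gives $\bar e\le\cR_1^+\bar e+C\cE$. Likewise $\bar e\ge\cR_1^-\bar e-C\cE$. Evaluate these inequalities at the extrema of $\bar e$. One of $\max\bar e-\bar e$ and $\bar e-\min\bar e$ is at least $\frac12\osc\bar e$ on half of each cell. Lemma \ref{lem:lower} therefore gives $\osc\bar e\le C\cE$.

Finally, \eqref{eq:twoscale} and Lemma \ref{lem:upper} give $|\E e_{2R}(0)-\E e_R(0)|\le C\cE$. Summing over the scales $2^jR$ proves \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}-- The Central Limit Theorem]
Let $X=\ep^{-n}\int\varphi u^\ep$ and $\nu=\varphi(\ep x)dx$, so that $\partial X/\partial\xi_z=m(\chi_z)$. In Steps 1--3 we may assume by linearity that $\varphi\ge0$. Let $\bar a=\bar A(\bar p)$. The function $\bar m$ is defined, and is unique, by duality with Theorem \ref{thm:linear}. Step 1 and \eqref{eq:sens} will show that $\bar m\in L^1\cap L^4$.

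\emph{Step 1: the weak limit of $m$.} Suppose $K\to\infty$ and $\ep K\to0$. Let $|f_0|\le1$ be supported in $B_{S/\ep}$, and solve $\phi_0-\ep^{-\sig}\bar a(\ep\,\cdot)\cdot\bL\phi_0=f_0$. Apply Lemma \ref{lem:linhom} and Corollary \ref{cor:C1} with $r=\sqrt K$. The commutator of $\varrho_K$ with $\bar a(\ep\,\cdot)$ is negligible, since $\bar a$ is uniformly continuous. So $\cR_{1/\ep}(\varrho_K*f_0)-\varrho_K*\phi_0\to0$ on the support of $\nu$, uniformly in $f_0$. Integrate against $\nu$, and use Lemma \ref{lem:upper} for the tails. We get
\begin{equation}\label{eq:weak}
\ep^n\|\varrho_K*m-\bar m(\ep\,\cdot)\|_{L^1}\to0\quad\text{in probability.}
\end{equation}

\emph{Step 2: $m(\chi_z)$ is the derivative of a local observable.} Write $U_z\approx U_z'$ if, for each $S$, the sum $\ep^n\sum_{|\ep z|\le S}\E|U_z-U'_z|$ tends to $0$ when $\ep\to0$ and then $K\to\infty$. It is enough to check this along sequences on which $K\to\infty$ slowly.

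Partition $\R^n$ into lattice cubes $B$ of side $K$, with corners $x_B$. Fix $\phi\in C_c^\infty$ equal to $1$ on $B_{4n}$, and put
\[
\phi_B=\phi\big(\tfrac{\cdot-x_B}K\big),\quad
\ell_B(w)=-\int w\,\bar a(\ep x_B)\cdot\bL\phi_B,\quad
\bar m_B=\fint_B\bar m(\ep\,\cdot).
\]
Let $h_B=\sum_{z\in B}\pm\chi_z$, with arbitrary signs, and let $f_B=\cR_{\theta K}h_B$. This function is H\"older continuous at scale $\theta K$. Where $\phi_B\ne1$ it is bounded by $C\theta^\sig\varpi((\cdot-x_B)/K)$. Consider the quantities
\[
m(h_B),\qquad m(f_B),\qquad \bar m_B\int\phi_Bf_B,\qquad \bar m_B\,\ell_B(Gh_B).
\]
Consecutive quantities differ by $o(K^n)$ on average over $B$, if we let $\theta\to0$ last. The first comparison is \eqref{eq:adj}. The second is \eqref{eq:weak} at scale $\sqrt K$. The third is Lemma \ref{lem:blow}, which applies to most cubes by Corollary \ref{cor:C1}. On the remaining cubes we use $|\ell_B(Gh_B)|\le CK^n$, from Lemma \ref{lem:growth}.

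Since the signs are arbitrary, $m(\chi_z)\approx\bar m_B\ell_B(G\chi_z)$ for $z\in B$. Average over all translates of the partition. With $\bar m_z$ the mean of $\bar m(\ep\,\cdot)$ over the unit cell at $z$, we obtain
\begin{equation}\label{eq:recip}
\frac{\partial X}{\partial\xi_z}\approx\bar m_z\frac{\partial}{\partial\xi_z}\ell_z^{K,\bar p(\ep z)}(u).
\end{equation}
Here $\ell^{K,p}(w)=-\int w\,\bar A(p)\cdot\bL\phi^K$, and $\phi^K$ is the average of $\phi_B$ over the cubes $B\ni0$.

\emph{Step 3: localization.} Integrating \eqref{eq:recip} in $\xi_z$ gives the same relation with $\Delta_z$ in place of $\partial/\partial\xi_z$. For fixed $K$, resampling $\xi_z$ changes $\ell_z^{K,p}(u)$ by a bounded amount. Apply Lemmas \ref{lem:start} and \ref{lem:local} both before and after the resampling. This gives
\[
\Delta_zX\approx\bar m_z\,Y^K_{\bar p(\ep z)}(\tau_z\om),\qquad
Y_p^K:=\int_0^1\big(H-H|_{\xi_0=t}\big)\,dt,
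\]
where $H=H_{\ell^{K,p},p}$. The variable $Y_p^K$ is bounded, and it is continuous in $p$ as an element of $L^1(\Om)$.

Use this relation first with $g=0$ and $p_0=p$. Its left side does not depend on $K$. So $Y^K_p$ converges in $L^1(\Om)$, locally uniformly in $p$, to some $Y_p$. By \eqref{eq:sens} and Fatou's lemma, $Y_p$ is locally bounded in $L^4(\Om)$. Hence it is continuous in $L^2(\Om)$. For general $g$, \eqref{eq:sens} now improves the convergence to
\begin{equation}\label{eq:L2}
\ep^n\sum_z\E\big|\Delta_zX-\bar m_zY_{\bar p(\ep z)}(\tau_z\om)\big|^2\to0 .
\end{equation}

\emph{Step 4: conclusion.} Put $Z_p=\E[Y_p|\mathcal F_0]$ and $\cV(p)=\E Z_p^2$. By \eqref{eq:mart}, \eqref{eq:L2} and orthogonality,
\[
\ep^{n/2}(X-\E'X)-\ep^{n/2}\sum_z\bar m_zZ_{\bar p(\ep z)}(\tau_z\om)\to0\quad\text{in }L^2(\Om).
\]
Approximate $\bar m(x)Z_{\bar p(x)}$ in $L^2(\R^n\times\Om)$ by finite sums $\sum_i\psi_i(x)Z_i$. Here $\psi_i\in C_c$, and each $Z_i$ is bounded, local, $\mathcal F_0$-measurable, and of mean zero in $\xi_0$. By orthogonality the resulting error in the sum is small, uniformly as $\ep\to0$. The central limit theorem for finitely dependent variables then gives \eqref{eq:clt}.

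It remains to show that $\cV(p)>0$. Take $g=0$, $p_0=p$ and $\varphi\ge0$ with $\int\varphi=1$. For $\Xi\in C_c^\infty(0,1)$,
\[
\E[\Xi'(\xi_z)\Delta_zX]=-\E[\Xi(\xi_z)m(\chi_z)] .
\]
Multiply by $\ep^n$ and sum over $|\ep z|\le S$. If $Z_p=0$, the left side tends to $0$ by \eqref{eq:L2}. By \eqref{eq:sens}, the right side is at most $-c_\chi/2$ when $S$ is large and $\Xi$ is close to $1$ in $L^2$. So $Z_p\ne0$.
\end{proof}

\section{Appendix-- Useful Facts}\label{sec:app}

\subsection{Known Estimates}
We use freely the existence, comparison and stability theory for $M^\pm$ \cite{CC,CS,FR}.

\begin{thm}[H\"older and Harnack Estimates, \cite{CC,CS,FR}]\label{thm:harnack}
If $M^+v\ge-b$ and $M^-v\le b$ in $B_2$, for a constant $b$, then $\|v\|_{C^\gam(B_1)}\le C(\|v\|_\infty+b)$ for some $\gam>0$. If also $v\ge0$ in $\R^n$, then $\sup_{B_1}v\le C(\inf_{B_1}v+b)$. If $\sig<2$, $v\ge0$ and $M^-v\le b$ in $B_2$, then $\int v\varpi\le C(\inf_{B_1}v+b)$.
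\end{thm}

By the usual absorption argument on small balls, the Harnack inequality persists for $v\ge0$ when the right sides $\pm b$ are replaced by $\pm Cv$.

\begin{thm}[Linear Estimates]\label{thm:linear}
Let $A\in\cA$ and $A\cdot\bL v=f$ in $B_1$. Then
\[
\|v\|_{C^{\sig+\gam}(B_{1/2})}\le C(\|v\|_\infty+\|f\|_{C^\gam}),\qquad
\sup_{B_{2/3}}|v|\le C(\|v\|_{L^1(\R^n)}+\|f\|_\infty).
\]
If $a:\R^n\to\cA$ is uniformly continuous, then $1-a\cdot\bL$ is an isomorphism from $H^{\sig,2q}$ onto $L^{2q}$, and $\bL$ maps $H^{\sig,2q}$ boundedly into $L^{2q}$.
\end{thm}

The local estimates are in \cite{CC,FR}. For the last statement, the bound $\|\bL v\|_{L^s}\le C\|A\cdot\bL v\|_{L^s}$, $1<s<\infty$, is the Calder\'on--Zygmund theorem if $\sig=2$ and follows from \cite[Theorem 1]{BB} if $\sig<2$. Freezing coefficients gives an a priori estimate up to the term $\|v\|_{L^{2q}}$. Lemma \ref{lem:upper} controls that term, and the method of continuity applies.

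\begin{thm}[ABP Estimate]\label{thm:abp}
There is $\theta>0$ such that, if $M^+v\ge-f$ in $B_1$ and $v\le0$ outside $B_1$, then $\sup v\le C\|f\|_\infty^{1-\theta}\|f\|_{L^1}^\theta$.
\end{thm}

This is classical for $\sig=2$, and it is \cite[Theorem 1.3]{GS} for the quadratic kernels. For general $\cA$ it follows from \cite[Theorem 1.3]{HZ}. Taken with zero drift and a cutoff in the position variable, that theorem gives $\E\int_0^{\tau\wedge1}|f|(V_t)\,dt\le C\|f\|_{L^s}$ for some $s<\infty$. Here $V$ is any jump process with predictable generator $a_t\cdot\bL$, $a_t\in\cA$, and $\tau$ is its exit time from $B_1$. Summing over unit time intervals replaces $\tau\wedge1$ by $\tau$. The supremum over controls solves the Dirichlet problem for $M^+$, and so it dominates $v$.

\subsection{Consequences Of The ABP Estimate}
\begin{lem}\label{lem:upper}
There is $q>\max(2,n/\sig)$ such that $\cR_r^+f(0)\le C\|f\|_{r,q}$.
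\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
Let $r=1$, let $f\ge0$ be supported in $B_1$, and let $v=\cR_1^+f$. Since $|\bL\varpi|\le C\varpi$, a dilate of $\varpi$ is a supersolution. So $v\le C\varpi\sup v$. Theorem \ref{thm:abp} in a large ball then gives $v\le C\varpi\|f\|_\infty^{1-\theta}\|f\|_{L^1}^\theta$. Split $f$ into dyadic levels and use the subadditivity of $\cR_1^+$. This gives $v\le C\varpi\|f\|_{L^q}$ for $q>1/\theta$. A partition of unity gives the general case.
\end{proof}

The next lemma is a form of the Fabes--Stroock estimate \cite{FS}; compare \cite{CSW}.

\begin{lem}\label{lem:lower}
Let $v\ge0$ and $f\ge0$ satisfy $M^-v\le v-f$ in $B_2$. Then $v\ge c\,|\{f\ge1\}\cap B_1|^C$ in $B_1$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
For large $b$, the function $\phi=e^{-b|x|^2}-e^{-bS^2}$ satisfies $M^-\phi\ge\phi$ in $B_S\setminus B_{1/4}$. By scaling and this barrier, we may suppose that $E\subset\{f\ge1\}$ lies in a unit cube $Q$ and that the inequality holds in a large ball $B_S$.

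The barrier and Theorem \ref{thm:abp} give $\eta,c_0>0$ with the following property. Suppose $E$ has density greater than $1-\eta$ in a dyadic cube $Q'\subset Q$, $w\ge0$, and $M^-w\le w-f+c_0$ in $B_S$. Then $w\ge c|Q'|^{\sig/n}$ in $3Q'$.

If $Q$ is such a cube, we are done. Otherwise let $E'$ be the union of the open parents of the maximal such cubes. Then $|E|\le(1-\eta)|E'|$. For continuous $0\le f'\le\mathbf 1_{E'}$, solve $M^-v'=v'-f'$ in $B_S$ with zero exterior data. A positive maximum $t$ of $c_0v'-v$ would be attained in $E'$. Then $w=v-c_0v'+t$ would contradict the property above. So $v\ge c_0v'$. Repeat the argument with $v'$, at most $C\log(2/|E|)$ times.
\end{proof}

The last lemma is a coarse substitute for Lin's $W^{2,\ep}$ estimate \cite{Lin}.

\begin{lem}\label{lem:hess}
Suppose $|w|\le\eta R^\sig$ in $\R^n$. Suppose $M^+w\ge-f$ and $M^-w\le f$ in $B_R$, where $f\ge0$ and $\fint_{B_R}f^q\le\eta^q$. Then for each observable $\ell$, all $R\ge C_\ell$ and all $t>0$,
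\[
\#\{y\in\Z^n\cap B_{R/2}:|\ell_y(w)|>t\}\le C_\ell(\eta/t)^cR^n ,
\]
where $c>0$ does not depend on $\ell$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:hess}]
Let $\ell$ be given by $a$ and $\phi$, and fix $S$ large compared with the support of $\phi$. For $x\in B_1(y)$ let $w_x^\pm$ and $w_x^a$ solve $M^\pm w_x^\pm=0$ and $a\cdot\bL w_x^a=0$ in $B_S(x)$, with exterior data $w$. Then $\ell_y(w_x^a)=0$ and $w_x^-\le w_x^a\le w_x^+$. By the ABP estimate, $w$ lies between $w^-_x$ and $w_x^+$ up to an error $C\|f\|_{L^q(B_S(x))}$.

The function $d=w_x^+-w_x^-\ge0$ satisfies $a\cdot\bL d\le0$ in $B_S(x)$. Use the mean value inequality if $\sig=2$, and the last part of Theorem \ref{thm:harnack} if $\sig<2$. We get
\[
|\ell_y(w)|\le C\,d(x)+C\|f\|_{L^q(B_S(x))}.
\]
Chebyshev's inequality handles the last term. By symmetry it remains to estimate the measure of the open set $E=\{x\in B_{3R/4}:w_x^+(x)-w(x)>t\}$.

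For continuous $0\le f_1\le\mathbf 1_E$ with support in $E$, solve $M^+Z=c_1tf_1-f$ in $B_R$, with $Z=\eta R^\sig$ outside. A positive maximum $s$ of $w-Z$ would be attained at some $x\in E$. Comparison in $B_S(x)$ would give
\[
w_x^+(x)\le Z(x)+s+Cc_1t=w(x)+Cc_1t .
\]
This is impossible for small $c_1$. So $w\le Z$. The ABP estimate and Lemma \ref{lem:lower}, with $f_1\uparrow\mathbf 1_E$, now give
\[
-\eta R^\sig\le C\eta R^\sig-c\,t\,R^\sig(|E|/R^n)^C .\qedhere
\]
\end{proof}

\end{document}
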